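\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title[Alterations of compact type]{Complex surfaces can be altered into \\ families of curves of compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
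We prove that every complex projective surface has an alteration which is a family of curves of compact type over a complete curve, and that every complex projective variety of dimension at least two carries a pencil whose local monodromies have finite order. The nodes of a Lefschetz pencil are traded for cusps, by means of functions on curves with odd ramification and the Tsen--Lang theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A connected projective nodal curve is of \emph{compact type} if its dual graph is a tree, or equivalently if its Jacobian is an abelian variety. A pencil has \emph{finite local monodromy} if a small loop around each singular member acts with finite order on the cohomology of a smooth member (see Definition \ref{def:pencil}).

Our main results are the following two theorems.

\begin{theorem}\label{thm:surface}
For every projective surface $Y$ there are a smooth projective surface $X$, a surjective morphism $X\to Y$, and a flat morphism $X\to B$ onto a smooth projective curve, all of whose fibres are of compact type. Each singular fibre is a smooth curve with elliptic tails of $j$-invariant $0$ attached.
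\end{theorem}

\begin{theorem}\label{thm:pencil}
Every projective variety of dimension $n\geq 2$ carries a pencil with finite local monodromy.
\end{theorem}

These belong to the problem of finding small \emph{dominant classes} of varieties, in the sense of Bogomolov and Husem\"oller \cite{BH}. It is conjectured in \cite{BB} that every variety has an alteration which is a tower of smooth fibrations of relative dimension one. In particular, some alteration should map to a complete curve in such a way that the cohomology of the fibres nowhere degenerates. Theorem \ref{thm:pencil}, followed by a base change, establishes this in every dimension. Theorem \ref{thm:surface} proves the surface case of the conjecture at the level of Jacobians: these form an abelian scheme over $B$. We do not obtain smooth fibres, so the conjecture itself remains open.

(For odd $n$, Theorem \ref{thm:pencil} is classical, since the local monodromies of a Lefschetz pencil are then reflections \cite{Lamotke}. For even $n$ they are transvections, of infinite order unless the vanishing cycles are zero. Neither a base change nor an alteration of the total space repairs this, because the cohomology of a smooth fibre injects into that of any smooth variety dominating it.)

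Our pencil has the form $\Phi\circ\pi$, where $\pi$ is a generic projection to the plane, with discriminant curve $\Delta$, and $\Phi(t,y)$ is a polynomial of large degree. Critical points have two sources, namely the critical points of $\Phi|_\Delta$ and those of $\Phi$. We arrange that both are of type $A_2$, a singularity whose monodromy has finite order and no eigenvalue $1$. For the first source, we find a function $f$ on $\Delta$ whose differential has only double zeros away from the cusps of $\Delta$ (Lemma \ref{lem:odd}). For the second, we extend $f$ to a polynomial satisfying
\[
\partial\Phi/\partial y=\psi^2
\]
for some polynomial $\psi$. The Hessian of $\Phi$ is then degenerate at every critical point.

The extension problem is a system of quadratic equations for $\psi$ over $\C[t]$. The Tsen--Lang theorem supplies isotropic vectors, along which the system becomes linear (Lemmas \ref{lem:hyperbolic} and \ref{lem:exists}). The solution found in this way is very special, but it has enough deformations for a general one to give no critical point worse than $A_2$ (Section \ref{sec:transversality}).

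Fibrations in nodal curves are the basis of de Jong's theory of alterations \cite{deJong}, which places no restriction on the dual graphs. Buonerba and Bogomolov \cite[Theorem 1]{BB} show that every threefold is dominated by one with a smooth morphism to a curve. We know of no earlier proof of Theorem \ref{thm:pencil} in any even dimension. The link between odd ramification and square roots of the canonical bundle, which we use in Section \ref{sec:odd}, is studied by Serre \cite{Serre}; for the existence of such functions on a given curve see Artebani and Pirola \cite{AP}.

All varieties are irreducible and defined over $\C$.

\section{Basic Definitions}

\begin{defn}\label{def:pencil}
A \emph{pencil} on a projective variety $Y$ consists of a birational morphism $\widehat Y\to Y$ from a smooth projective variety, and a surjective morphism $\varphi:\widehat Y\to\bP^1$ with connected fibres. The \emph{local monodromy} at $c\in\bP^1$ is the automorphism of $H^*(\varphi^{-1}(c');\Q)$, for $c'\neq c$ close to $c$, induced by a small loop around $c$. The pencil has \emph{finite local monodromy} if this has finite order for every $c$.
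\end{defn}

\begin{defn}
A critical point of a holomorphic function of $k$ variables is of \emph{type $A_2$} if, in suitable local coordinates and up to an additive constant, the function is $x_1^3+x_2^2+\cdots+x_k^2$. The \emph{local degree} of a non-constant function $f$ at a point $p$ of a smooth curve is $\ord_p(f-f(p))$.
\end{defn}

\begin{remark}\label{rem:A2}
A critical point is of type $A_2$ exactly when the Hessian has a one-dimensional kernel on which the cubic term is non-zero. Its vanishing cohomology has rank two, and the monodromy $T$ has eigenvalues $(-1)^{k-1}e^{\pm2\pi i/3}$. Hence $T^4+T^2+1=0$.
\end{remark}

\begin{defn}
A holomorphic map from an $n$-fold to a surface has a \emph{fold}, respectively a \emph{Whitney cusp}, at a point if in suitable local coordinates it is
\[
(u,\ v_1^2+\cdots+v_{n-1}^2),\qquad\text{respectively}\qquad (u,\ v_1^3+uv_1+v_2^2+\cdots+v_{n-1}^2).
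\]
\end{defn}

The critical values of a fold form a smooth branch, and those of a Whitney cusp form an ordinary cusp. In both cases the image of the differential is the tangent line to that branch.

\begin{defn}\label{def:adapted}
A curve $\Delta\subset\bP^2$ is \emph{admissible} if it is irreducible of degree at least $2$, and its singularities are nodes and an even number of ordinary cusps. Let $\nu:R\to\Delta$ be its normalisation, and let $\Lambda$ be a line transverse to $\Delta$. A polynomial $\Phi$ of degree $m\geq2$ on $\A^2=\bP^2\setminus\Lambda$ is \emph{adapted} to $\Delta$ if:
\begin{enumerate}
\item\label{it:infinity} its leading form has $m$ distinct zeros on $\Lambda$, none of them on $\Delta$;
\item\label{it:plane} its critical points lie off $\Delta$ and are of type $A_2$;
\item\label{it:curve} $\Phi\circ\nu$ has local degree $2$ over the cusps, $1$ over the nodes, and $1$ or $3$ at all other points of $\nu^{-1}(\A^2)$.
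\end{enumerate}
\end{defn}

Most of our work, in Sections \ref{sec:odd}--\ref{sec:transversality}, goes into the next statement.

\begin{theorem}\label{thm:adapted}
Every admissible curve has an adapted polynomial, for a suitable line $\Lambda$.
\end{theorem}

\section{Construction of the Projection}

Apart from the parity of the number of cusps, the following is standard; compare \cite{Mather}, and \cite{CF} for surfaces.

\begin{lemma}\label{lem:projection}
Let $Y$ be a projective variety of dimension $n\geq2$. There are a birational morphism $Y'\to Y$ from a smooth projective variety, and a surjective morphism $\pi:Y'\to\bP^2$, with the following properties. The critical locus $R$ of $\pi$ is a smooth connected curve, and $\pi|_R$ is the normalisation of an admissible curve $\Delta$. The map $\pi$ has Whitney cusps at the points of $R$ over the cusps of $\Delta$, and folds at all other points of $R$.
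\end{lemma}

\begin{proof}
We may assume that $Y$ is smooth, and also that its Euler characteristic $\chi(Y)$ is even. The latter is automatic for odd $n$, while for even $n$ blowing up a point changes $\chi(Y)$ by the odd number $n-1$.

Let $L$ be an even power of an ample line bundle, so large that the jet bundle $J^1L$ is ample and that sections of $L$ realise arbitrary $3$-jets at any three distinct points. Three general sections have a smooth base locus of codimension $3$, which is empty if $n=2$. Blowing it up gives $\pi:Y'\to\bP^2$, and $\pi$ is a submersion along the exceptional divisor. Away from the base locus, the $3$-jets of $\pi$ at any three distinct points depend submersively on the sections. By generic smoothness, $\pi$ is therefore transverse to the usual multijet strata. So its singularities are folds and Whitney cusps \cite{Whitney,Morin}, and the only coincidences of critical values are transverse crossings of two fold branches.

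The curve $R$ is the locus where $\cO_Y^3\to J^1L$ has rank at most $2$. A degeneracy locus of positive expected dimension, for a map from a trivial bundle to an ample bundle, is non-empty and connected \cite{FL}. Thus $\Delta=\pi(R)$ is irreducible, with only nodes and cusps. Its degree $L\cdot R$ is even, and so at least $2$.

Let $\kappa$ be the number of cusps. Projecting $\Delta$ from a general point gives a map $R\to\bP^1$ with simple ramification. It ramifies over the cusps and at the points of tangency of the projecting lines. The latter are the singular points of the members of a general pencil in $|L|$, and there are $c_n(J^1L)$ of them. By Riemann--Hurwitz, $\kappa+c_n(J^1L)$ is even. Since $L$ is a square, $c_n(J^1L)\equiv c_n(\Omega^1_Y)\equiv\chi(Y)\equiv0\pmod 2$. Hence $\kappa$ is even.
\end{proof}

\section{Functions with Odd Ramification}\label{sec:odd}

We begin with a familiar fact about systems of quadrics of large rank, cf.\ \cite{Birch}.

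\begin{lemma}\label{lem:quadrics}
Let $Q_1,\dots,Q_k$ be polynomials of degree at most $2$ on $\C^v$. Suppose that every non-trivial linear combination of their quadratic parts has rank at least $2k$. Then their common zero set is non-empty and of pure codimension $k$.
\end{lemma}

\begin{proof}
Write $Q=(Q_1,\dots,Q_k)=Q^{(2)}+Q^{(1)}+Q^{(0)}$ as a sum of homogeneous parts. The critical points of $Q^{(2)}:\C^v\to\C^k$ lie in the kernels of a $\bP^{k-1}$ of quadratic forms, so they form a set of dimension at most $v-k-1$. The cone $C=\{Q^{(2)}=0\}$ has dimension at least $v-k$ everywhere. Hence $Q^{(2)}$ is a submersion at the general point of each component of $C$, and $\dim C=v-k$.

Near such a point, the implicit function theorem solves $Q^{(2)}(x)+\epsilon Q^{(1)}(x)+\epsilon^2Q^{(0)}=0$ for small $\epsilon\neq0$, and then $Q(x/\epsilon)=0$. The points at infinity of $\{Q=0\}$ lie in $\bP(C)$, so no component has dimension greater than $v-k$.
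\end{proof}

\begin{lemma}\label{lem:odd}
Let $R$ be a smooth connected projective curve. Let $D$ and $Z$ be non-zero effective divisors with disjoint supports, with $D$ reduced. Let $g$ be a non-constant rational function, regular on the support $|Z|$, such that $\sum_{p\in|Z|}\ord_p(dg)$ is even. Then for every sufficiently large odd $m$ there is a rational function $f$ such that:
\begin{enumerate}
\item the divisor of poles of $f$ is $mD$;
\item $f-g$ vanishes on the subscheme $Z$;
\item every zero of $df$ outside $|Z|$ has order exactly $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E=\sum_{p\in|Z|}\ord_p(dg)\,p$. By the parity assumption there is a line bundle $\Theta$ with $\Theta^2\cong K_R(-E)$. Near $p\in|Z|$ we can write $dg=h_p^2$, where $h_p$ is a local holomorphic generator of $\Theta$. Let $m=2e-1$. For large $e$, the sections $h\in H^0(\Theta(eD))$ which agree with the $h_p$ on $Z$ form an affine space $A_e$ under $V_e=H^0(\Theta(eD-Z))$. Put $R^\circ=R\setminus D$, and consider on $A_e$ the equations
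\begin{equation}\label{eq:periods}
\int_\gamma h^2=g(\partial\gamma),\qquad \gamma\in H_1(R^\circ,|Z|;\C).
\end{equation}
They amount to $k$ quadratic equations, where $k$ does not depend on $e$. If they hold, then $h^2=df$ for a rational function $f$ which is regular on $R^\circ$ and equal to $g$ on $|Z|$. Since $df-dg$ vanishes on $Z$, so does $f-g$.

We claim that, for $\gamma\neq0$, the bilinear form $\int_\gamma hh'$ on $\bigcup_eV_e=H^0(R^\circ,\Theta(-Z))$ has no kernel. If $h\neq0$ were in the kernel, then $\int_\gamma$ would annihilate all regular $1$-forms on $R^\circ$ vanishing on a certain divisor $Z'$. As $R^\circ$ is affine, any regular $1$-form is the sum of such a form and of $dG$, for a regular function $G$ which is zero on $|Z|$. So $\int_\gamma$ would annihilate all regular $1$-forms. Testing on exact forms gives $\partial\gamma=0$, and then $\gamma=0$ by the algebraic de Rham theorem. This proves the claim.

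Consequently the closed sets of classes $[\gamma]\in\bP^{k-1}$ for which the form has rank less than $2k+4$ on $V_e$ decrease with $e$ and have empty intersection. They are therefore empty for large $e$. Restriction to a subspace of codimension $c$ lowers the rank by at most $2c$. So Lemma \ref{lem:quadrics} applies to \eqref{eq:periods} on $A_e$, and on all its affine subspaces of codimension at most $2$.

In particular, solutions exist. By Riemann--Roch, vanishing at a given point of $D$ defines an affine subspace of $A_e$ of codimension $1$, and vanishing twice at a given point of $R^\circ\setminus|Z|$ defines one of codimension $2$. These conditions have the same codimensions in the set of solutions. A general solution $h$ is thus non-zero along $D$ and has only simple zeros. This gives (1) and (3).
\end{proof}

\section{Primitives of Squares}\label{sec:squares}

For this section and the next, fix an admissible curve $\Delta$ of degree $r$, with normalisation $\nu:R\to\Delta$. Choose homogeneous coordinates $(s:t:y)$ so that $(0:0:1)\notin\Delta$ and the line $\{y=0\}$ is transverse to $\Delta$. Put $S=\C[s,t]$ and $P=S[y]$, and let $W\in P$ be the equation of $\Delta$ which is monic in $y$. Graded pieces are indicated by subscripts.

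\begin{defn}
Let $M=P/(WP+S)$. This is a free graded $S$-module with basis $y,\dots,y^{r-1}$. We define a symmetric $S$-bilinear pairing by
\[
P_i\times P_j\to M_{i+j+1},\qquad \pair{\theta}{\eta}=\Big[\int_0^y\theta\eta\,dy\Big].
\]
\end{defn}

Thus $\pair{\psi}{\psi}=[F]$ says that some primitive of $\psi^2$ agrees with $F$ on $\Delta$. Setting $s=1$ and extending scalars to $K=\C(t)$, we get a pairing on $K[y]$ with values in a $K$-vector space $M_K$ of dimension $r-1$.

\begin{lemma}\label{lem:independent}
If $\theta_1,\dots,\theta_k\in K[y]$ are linearly independent over $K$, then the map $K[y]\to M_K^k$ given by $\eta\mapsto(\pair{\theta_i}{\eta})_i$ is surjective.
\end{lemma}

\begin{proof}
It suffices to prove this after specialising $t$ to a complex number for which the $\theta_i$ are defined and remain independent, and $W$ has distinct roots $c_1,\dots,c_r$. A functional annihilating the image is given by numbers $\lambda_{ij}$ with $\sum_j\lambda_{ij}=0$, such that the polynomials $\Theta_j=\sum_i\lambda_{ij}\theta_i$ satisfy
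\[
\sum_{j=1}^r\int_0^{c_j}\Theta_j\,\eta\,dy=0\qquad\text{for all }\eta\in\C[y].
\]
The identity then also holds for $\eta=e^{xy}$. Integrate by parts. The terms at $0$ cancel, since $\sum_j\Theta_j=0$, and we are left with
\[
\sum_{j=1}^re^{c_jx}\sum_{i\geq0}(-1)^i\,\Theta_j^{(i)}(c_j)\,x^{-i-1}=0.
\]
The functions $e^{c_jx}$ are linearly independent over $\C(x)$. So every $\Theta_j$ is zero, and hence so is every $\lambda_{ij}$.
\end{proof}

\begin{lemma}\label{lem:hyperbolic}
There are a non-zero form $\delta\in S$, divisible by the discriminant of $W$ with respect to $y$, and forms $a_i,\eta_{ij}\in P$, for $1\leq i\leq3$ and $1\leq j\leq r-1$, such that
\[
\pair{1}{a_i}=\pair{1}{\eta_{ij}}=\pair{\eta_{ij}}{\eta_{i'j'}}=0,\qquad
\pair{a_i}{\eta_{i'j}}=\begin{cases}\delta y^j&\text{if }i=i',\\ 0&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
We first work over $K$. The Tsen--Lang theorem \cite{Lang} says that $r-1$ quadratic forms in more than $2(r-1)$ variables over $K$ have a non-trivial common zero. If $A\subset K[y]$ is a finite-dimensional subspace, then $A^\perp$ has finite codimension, so it contains a subspace of dimension $2r-1$ meeting $A$ trivially. There is therefore an $\eta\in A^\perp\setminus A$ with $\pair{\eta}{\eta}=0$.

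Starting from $A=K$ and repeating, we find isotropic elements $\eta_{ij}$ which are orthogonal to each other and to $1$, and which together with $1$ are linearly independent. Lemma \ref{lem:independent} provides elements $a_i$ satisfying the remaining identities with $1$ in place of $\delta$. Clearing denominators and homogenising gives $\pair{a_i}{\eta_{ij}}=\delta_{ij}y^j$ for non-zero forms $\delta_{ij}\in S$. Let $\delta$ be a common multiple of these forms and the discriminant, and multiply $\eta_{ij}$ by $\delta/\delta_{ij}$.
\end{proof}

Fix such data and put $d=\deg\delta$. Lemma \ref{lem:hyperbolic} does not refer to the basis $s,t$ of $S_1$, so we may now take $s$ to be a general element of $S_1$. Then $s\nmid\delta$, and so $\Lambda=\{s=0\}$ is transverse to $\Delta$. Moreover, the point $\{s=y=0\}$ lies on no tangent line to a branch of $\Delta$ at a point of the finite set $\Delta\cap\{\delta=0\}$, since $\{y=0\}$ is not one of those lines. Note that this finite set contains all the singular points of $\Delta$.

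From now on $N$ is an integer which is sufficiently large in terms of these choices, and $m=2N+1$.

\begin{lemma}\label{lem:F}
There is a form $F=s^{2N}y+\delta^4F_0\in P_m$, with $F_0\in P_{m-4d}$, which has no zero on $\Delta\cap\Lambda$ and for which $f=\nu^*(F/s^m)$ satisfies condition \eqref{it:curve} of Definition \ref{def:adapted}. The points where $f$ has local degree $3$ lie over $\{\delta\neq0\}$.
\end{lemma}

\begin{proof}
Let $D=\nu^*\Lambda$ and $g=\nu^*(y/s)$. Let $Z$ be a divisor with support $\nu^{-1}\{\delta=0\}$ and with all multiplicities at least $3$. Since this support contains that of the conductor, we can take $Z$ so large that every regular function on $R\setminus D$ vanishing on $Z$ is $(\delta/s^d)^4$ times a regular function on $\Delta\setminus\Lambda$.

By the choice of $s$, the local degree of $g$ at a point of $|Z|$ is $2$ over a cusp and $1$ otherwise. The number of cusps is even, so Lemma \ref{lem:odd} yields a function $f$. It has the same local degrees as $g$ on $|Z|$, and local degree $1$ or $3$ elsewhere on $R\setminus D$. Now $s^m(f-g)/\delta^4$ is a global section of $\cO_\Delta(m-4d)$, and so it is the restriction of a form $F_0$. Finally, $F$ has no zero on $\Delta\cap\Lambda$ because the poles of $f$ have order exactly $m$.
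\end{proof}

\begin{defn}
Let $\cZ\subset P_N$ be the locally closed set of forms $\psi$ such that
\begin{equation}\label{eq:Z}
\pair{\psi}{\psi}=[F]\qquad\text{and}\qquad\pair{\psi}{P_{N-3}}=M_{2N-2}.
\end{equation}
\end{defn}

\begin{lemma}\label{lem:exists}
The set $\cZ$ is non-empty.
\end{lemma}

\begin{proof}
Put $e_i=N-2d-\deg a_i$ and
\[
u_1=s^{e_1},\qquad u_2=s^{\lfloor e_2/2\rfloor}t^{\lceil e_2/2\rceil},\qquad u_3=t^{e_3}.
\]
A monomial of $S$ of degree at least $3N/2$ which is divisible by neither $u_1$ nor $u_3$ has both exponents greater than $N/2$, so it is divisible by $u_2$. As $N$ is large, $(u_1,u_2,u_3)M$ therefore contains $M_k$ for all $k\geq 2N-4d-2$.

Let $a=\sum u_ia_i\in P_{N-2d}$, and let $I\subset P$ be the graded $S$-submodule generated by the $\eta_{ij}$. Since $\pair{a}{\eta_{ij}}=\delta u_iy^j$, we have
\begin{equation}\label{eq:image}
\pair{a}{I}=\delta\,(u_1,u_2,u_3)M.
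\end{equation}
So there is an $\eta\in I_{N-d}$ with $2\pair{a}{\eta}=\delta\,([F_0]-\pair{a}{a})$. Set
\[
\psi=s^N+\delta^2a+\delta\eta.
\]
The orthogonality relations of Lemma \ref{lem:hyperbolic} give
\[
\pair{\psi}{\psi}=s^{2N}y+\delta^4\pair{a}{a}+2\delta^3\pair{a}{\eta}=[F].
\]

It remains to check the second condition in \eqref{eq:Z}. On $I$ we have $\pair{\psi}{\cdot}=\delta^2\pair{a}{\cdot}$, so by \eqref{eq:image} the space $\pair{\psi}{P_{N-3}}$ contains $\delta^3M_{2N-2-3d}$. Set $s=1$ and $A=\C[t]/(\delta^3)$. As $s\nmid\delta$, the quotient $M_{2N-2}/\delta^3M_{2N-2-3d}$ embeds in $M\otimes_SA$. The $A$-linear map
\[
\pair{\psi}{\cdot}:\ \bigoplus_{j=0}^{r-2}Ay^j\longrightarrow M\otimes_SA
\]
is congruent modulo the nilpotent element $\delta$ to $y^j\mapsto y^{j+1}/(j+1)$, so it is bijective. Once $N\geq3d+r$, every element of its source is represented by a form in $P_{N-3}$. The result follows.
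\end{proof}

\section{Transversality Computations}\label{sec:transversality}

Since $M$ is generated in degrees less than $r$, each $\psi\in\cZ$ satisfies
\begin{equation}\label{eq:onto}
\pair{\psi}{S_kP_{N-3}}=M_{2N-2+k}\qquad\text{for all }k\geq0.
\end{equation}
Taking $k=3$, we see that $\cZ$ is smooth of pure dimension, with tangent space
\[
T_\psi\cZ=\{\eta\in P_N:\pair{\psi}{\eta}=0\}.
\]
As $S\cap WP=0$, there is a unique $\Phi\in P_m$ with
\begin{equation}\label{eq:Phi}
\Phi_y=\psi^2,\qquad\Phi\equiv F\pmod W.
\end{equation}
It is a regular function of $\psi\in\cZ$. Its derivative in the direction $\eta$ is the unique $G\in WP$ with $G_y=2\psi\eta$.

We study $\psi$ one line at a time. Let $\tau$ be either $(1,t_0)$, with $t_0\in\C$, or $(0,1)$, and let $l_\tau$ be $t-t_0s$ or $s$ respectively. A subscript $\tau$ denotes the substitution $(s,t)=\tau$. Thus $M/l_\tau M$ specialises to $M_\tau=\C[y]/(W_\tau\C[y]+\C)$.

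\begin{defn}
Let $V\subset\C[y]$ be the space of polynomials of degree at most $N-3$. For $\psi\in\cZ$, let $V_{\psi,\tau}$ be the kernel of the map $V\to M_\tau$ given by $\theta\mapsto[\int_0^y\psi_\tau\theta\,dy]$. For $\theta\in V_{\psi,\tau}$, let $G_\theta$ be the primitive of $2\psi_\tau\theta$ which is divisible by $W_\tau$.
\end{defn}

\begin{lemma}\label{lem:lift}
Let $\psi\in\cZ$, $\theta\in V_{\psi,\tau}$ and $k\in\{0,1,2\}$. There is a tangent vector $l_\tau^k\eta\in T_\psi\cZ$ with $\eta_\tau=\theta$. The corresponding derivative of $\Phi$ is $l_\tau^kG$, where $G_\tau=G_\theta$.
\end{lemma}

\begin{proof}
Lift $\theta$ to a form $\tilde\eta\in P_{N-k}$. Then $\pair{\psi}{\tilde\eta}=l_\tau\mu$ for some $\mu\in M_{2N-k}$. By \eqref{eq:onto}, $\mu=\pair{\psi}{\eta'}$ for some $\eta'\in P_{N-k-1}$. The form $\eta=\tilde\eta-l_\tau\eta'$ satisfies $\pair{\psi}{\eta}=0$. Take $G$ to be the primitive of $2\psi\eta$ lying in $WP$.
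\end{proof}

\begin{lemma}\label{lem:free}
There is a dense open subset $\cZ^\circ\subset\cZ$ such that the following hold for all $\psi\in\cZ^\circ$, all $\tau$ and all $p\in\C$.
\begin{enumerate}
\item[(a)] If $W_\tau(p)\neq0$, then $\theta\mapsto(\theta(p),\theta'(p),G_\theta(p))$ maps $V_{\psi,\tau}$ onto $\C^3$.
\item[(b)] If $W_\tau$ has distinct roots, then $\theta(p)\neq0$ for some $\theta\in V_{\psi,\tau}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A_{\tau,p}=\C[y]/((y-p)W_\tau)$. Let $\cB_\tau$ be the constructible set of polynomials $\xi$ of degree at most $N$ which satisfy a relation
\begin{equation}\label{eq:relation}
\lambda\Big(\int_0^y\xi\theta\,dy\Big)+\beta\,\theta(p)+\beta'\,\theta'(p)=0\qquad\text{for all }\theta\in V.
\end{equation}
Here $p,\beta,\beta'\in\C$ are arbitrary, and $\lambda$ is any functional on $A_{\tau,p}$ which is zero on constants and \emph{non-zero on some idempotent}.

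We first show that if (a) or (b) fails, then $\psi_\tau\in\cB_\tau$. If (b) fails, then \eqref{eq:relation} holds for $\xi=\psi_\tau$, with $(\beta,\beta')=(1,0)$ and $\lambda$ a functional on $M_\tau$. Taking $\theta=1$ shows that $\lambda\neq0$. The algebra $\C[y]/(W_\tau)$ is spanned by idempotents, and these lift to $A_{\tau,p}$. So $\psi_\tau\in\cB_\tau$.

Suppose that (a) fails, so that $\alpha G_\theta(p)+\beta\theta(p)+\beta'\theta'(p)$ vanishes on $V_{\psi,\tau}$ for some $(\alpha,\beta,\beta')\neq0$. For $H\in\C[y]$, let $H^\flat$ be $H$ minus the constant term of its remainder modulo $W_\tau$. Then \eqref{eq:relation} holds for $\xi=\psi_\tau$ and
\[
\lambda(H)=2\alpha H^\flat(p)+\lambda_0(H),
\]
where $\lambda_0$ is a suitable functional on $M_\tau$. This $\lambda$ factors through $A_{\tau,p}$ and is zero on constants. Assume that it is zero on all idempotents. The idempotent $W_\tau/W_\tau(p)$ gives $\alpha=0$. If $W_\tau$ divides $\theta$, then $\int_0^y\psi_\tau\theta\,dy$ is a linear combination of idempotents in $A_{\tau,p}$. So putting $\theta=(y-p)W_\tau$ and then $\theta=W_\tau$ in \eqref{eq:relation} gives $\beta'=\beta=0$. This contradiction shows that $\psi_\tau\in\cB_\tau$.

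Next we bound the dimension of $\cB_\tau$. The data $(p,\lambda,\beta,\beta')$ depend on $r+3$ parameters. Fix them, together with an idempotent $\epsilon$ such that $\lambda(\epsilon)\neq0$. Let $\xi\neq0$ have degree $k\leq N-r-2$. Lift $\epsilon$ to an idempotent of $\C[y]/((y-p)W_\tau\xi^2)$, represented by a polynomial $H$ of degree at most $r+2k$. At a root of $\xi$ of multiplicity $\mu$, the derivative $H'$ vanishes to order at least $2\mu-1$. Hence $\theta=H'/\xi$ is a polynomial, of degree at most $r+k-1\leq N-3$, and
\[
\lambda\Big(\int_0^y\xi\theta\,dy\Big)=\lambda(\epsilon)\neq0.
\]
So two distinct solutions of \eqref{eq:relation} never differ by a polynomial of degree at most $N-r-2$. The solutions therefore form an affine space of dimension at most $r+2$, and $\dim\cB_\tau\leq2r+5$.

Finally, by Lemma \ref{lem:lift} the differential of the map $\psi\mapsto\psi_\tau$ has rank at least $\dim V_{\psi,\tau}\geq N-r-1$ at every point of $\cZ$. Thus $\{\psi:\psi_\tau\in\cB_\tau\}$ has codimension at least $N-3r-6\geq2$ in $\cZ$. Since $\tau$ varies in a one-dimensional family, the union of these sets is nowhere dense.
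\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adapted}]
Let $\psi\in\cZ^\circ$ be general, and define $\Phi$ by \eqref{eq:Phi}. We check that $\Phi(1,t,y)$ is adapted to $\Delta$. Condition \eqref{it:curve} holds by Lemma \ref{lem:F}.

For condition \eqref{it:infinity}, the case $k=3$ of \eqref{eq:onto} shows that each tangent space of $\cZ$ meets $y^N+S_3P_{N-3}$. So the coefficient of $y^N$ in a general $\psi$ is non-zero, and $\Phi(0,1,y)$ has degree $m$. Its roots lie off $\Delta$ by Lemma \ref{lem:F}. A root $p$ is multiple only if $\psi(0,1,p)=0$. By Lemma \ref{lem:lift} with $k=0$ and Lemma \ref{lem:free}(a), the conditions $\Phi(0,1,p)=\psi(0,1,p)=0$ have codimension $2$ in $\cZ^\circ$ for each $p$. A general $\psi$ therefore satisfies them for no $p$.

For condition \eqref{it:plane}, consider first the points of $\Delta$. At a critical point of $\Phi$, the local degree of $\Phi\circ\nu$ would be at least twice the multiplicity of the branch. So only the finitely many points of local degree $3$ can be critical. These do not depend on $\psi$, and $\delta$ is non-zero there. By Lemmas \ref{lem:lift} and \ref{lem:free}(b), a general $\psi$ vanishes at none of them, and then $\Phi_y\neq0$.

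Now fix a point $(t_0,p)\in\A^2\setminus\Delta$, and consider the map
\[
\cZ^\circ\to\C^4,\qquad\psi\mapsto(\psi,\ \psi_y,\ \Phi_t,\ \Phi_{tt})(1,t_0,p).
\]
It is a submersion, by Lemmas \ref{lem:lift} and \ref{lem:free}(a). Indeed, the tangent vectors with $k=0$ move the first two coordinates arbitrarily, while those with $G_\theta(p)=1$ and $k=1,2$ have images $(0,0,1,*)$ and $(0,0,0,2)$. Hence each of the systems
\[
\psi=\Phi_t=\psi_y=0\qquad\text{and}\qquad\psi=\Phi_t=\Phi_{tt}=0
\]
has codimension $3$ in $\cZ^\circ\times(\A^2\setminus\Delta)$, and so has no solution for general $\psi$. At a critical point of $\Phi$ we have $\psi=\Phi_t=0$, and therefore
\[
\Phi_{yy}=\Phi_{ty}=0,\qquad\Phi_{tt}\neq0,\qquad\Phi_{yyy}=2\psi_y^2\neq0.
\]
By Remark \ref{rem:A2}, the point is of type $A_2$.
\end{proof}

\section{Proof of the Main Theorems}

Take $\pi:Y'\to\bP^2$ and $\Delta$ as in Lemma \ref{lem:projection}. Take a line $\Lambda=\{s=0\}$ and an adapted polynomial, written as a form $\Phi$ of degree $m$. We use the same letters for the pull-backs of $s$ and $\Phi$ to $Y'$, and define
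\[
\cY=\{(x,c)\in Y'\times\bP^1:\ \Phi(x)=c\,s(x)^m\},\qquad\varphi:\cY\to\bP^1.
\]
The projection $\cY\to Y'$ is birational. Each fibre $\cY_c$ is the preimage of a plane curve under $\pi$, and so is connected.

\begin{lemma}\label{lem:critical}
Over $\A^1$, the variety $\cY$ is smooth, and the critical locus of $\varphi$ is a disjoint union of points of type $A_2$ and of the smooth fibres $\pi^{-1}(p)$, where $p$ runs over the critical points of $\Phi$.
\end{lemma}

\begin{proof}
At a point where $s=\Phi=0$, condition \eqref{it:infinity} of Definition \ref{def:adapted} shows that $\pi$ is a submersion and that $\cY_c$ is smooth for all $c\neq\infty$. The rest of $\varphi^{-1}(\A^1)$ is isomorphic to $\pi^{-1}(\A^2)$, and there $\varphi=\Phi\circ\pi$. Off $R$ the map $\pi$ is a submersion, so the critical points of $\varphi$ are the preimages of those of $\Phi$. The latter lie off $\Delta$.

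At a Whitney cusp, $\Phi\circ\nu$ has local degree $2$. This means that $d\Phi$ is non-zero on the cuspidal tangent, which is the image of $d\pi$, so the point is not critical. At a fold we have $\varphi=\Phi(u,\sum v_i^2)$ in local coordinates, and $\Phi\circ\nu=\Phi(u,0)$. If the point is critical, then $\Phi(u,0)$ has local degree $3$. Since $d\Phi\neq0$, the derivative of $\Phi$ in its second argument is non-zero. The point is therefore of type $A_2$.
\end{proof}

\begin{lemma}\label{lem:infinity}
After the base change $c=w^{-m}$ and normalisation, the family $\varphi$ is smooth near $w=0$.
\end{lemma}

\begin{proof}
The pulled-back family is given by $s^m=w^m\Phi$. Let $z$ be the tautological section on the total space of $\pi^*\cO(1)$, and consider in that space the family
\[
z^m=\Phi,\qquad s=wz.
\]
It is finite over the first family, and isomorphic to it for $w\neq0$. Its fibre at $w=0$ is the cyclic cover $z^m=\Phi$ of $\pi^{-1}(\Lambda)$. Now $\pi^{-1}(\Lambda)$ is smooth because $\Lambda$ is transverse to $\Delta$, and $\Phi$ cuts out a smooth divisor on it by condition \eqref{it:infinity}. So this fibre is smooth, of the expected dimension. Hence the second family is smooth near $w=0$, and it is the normalisation of the first.
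\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
Let $\widehat Y\to\cY$ be a resolution which is an isomorphism over $\A^1$. This defines a pencil on $Y$. By Lemma \ref{lem:infinity}, its local monodromy at $\infty$ has order dividing $m$.

Let $T$ be the local monodromy at $c\in\A^1$. We use the $T$-equivariant exact sequence of vanishing cycles \cite[Section 4.2]{Dimca},
\[
H^i(\cY_c;\Q)\to H^i(\cY_{c'};\Q)\to\mathbb{H}^i(\cY_c;\phi_{\varphi-c}\Q),
\]
in which $T$ acts trivially on the first term. The last term is a direct sum over the pieces of the critical locus in Lemma \ref{lem:critical}. An isolated point contributes the vanishing cohomology of an $A_2$ point. Near a critical point $p$ of $\Phi$, the map $\pi$ is a topologically trivial fibration. So $\pi^{-1}(p)$ contributes the vanishing cohomology of $\Phi$ at $p$ tensored with $H^*(\pi^{-1}(p);\Q)$, and $T$ acts through the first factor.

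By Remark \ref{rem:A2}, the operator $T^4+T^2+1$ annihilates the last term. Hence $(T-1)(T^4+T^2+1)$ annihilates the middle term, and $T^6=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $n=2$. By Lemma \ref{lem:critical}, each fibre $\cY_c$ with $c\neq\infty$ is a reduced connected curve whose only singularities are ordinary cusps. In particular it is irreducible.

Choose a finite cover $B\to\bP^1$ whose ramification index is $6$ at every point over a finite critical value, and $m$ at every point over $\infty$. A compositum of two cyclic covers will do, since further branching over regular values is allowed. Let $X_0$ be the normalisation of $\cY\times_{\bP^1}B$. By Lemma \ref{lem:infinity}, the map $X_0\to B$ is smooth except at the points over the cusps. There $X_0$ has the form
\[
x_1^3+x_2^2=w^6,
\]
where $w$ is a local coordinate on $B$.

Let $X\to X_0$ be the blow-up of these points with weights $(2,3,1)$. This is the usual stable reduction of a cusp \cite[Section 3.C]{HM}. The surface $X$ is smooth. Each exceptional curve is the elliptic curve $\{x_1^3+x_2^2=w^6\}\subset\bP(2,3,1)$, which has $j$-invariant $0$. It has multiplicity one in its fibre, and meets the normalisation of $\cY_c$ transversely in a single point. So the fibres of $X\to B$ are as stated, and the composite $X\to\cY\to Y$ is surjective.
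\end{proof}

\begin{remark}
The variety $Y$ enters the construction of $\Phi$ only through the plane curve $\Delta$. Also, the data in Theorem \ref{thm:surface} can be spread out and specialised, so that theorem holds over every algebraically closed field of characteristic zero.
\end{remark}

\section{Towards smooth fibrations}

If a surface is dominated by a smooth family of curves over a complete curve, then its transcendental cohomology comes from an abelian scheme over that curve. Theorem \ref{thm:surface} shows that this consequence holds for every surface, so it cannot be used to disprove the conjecture of \cite{BB}.

\begin{corollary}
For every smooth projective surface $Y$ there is an abelian scheme $J\to B$ over a smooth projective curve such that $H^2(Y;\Q)$ is isomorphic to a Hodge substructure of $H^2(J;\Q)\oplus\Q(-1)^k$, for some $k$.
\end{corollary}

\begin{proof}
Take $q:X\to B$ as in Theorem \ref{thm:surface}. As the fibres are of compact type, $J=\operatorname{Pic}^0_{X/B}$ is an abelian scheme \cite[Chapter 9]{BLR}. Moreover $\mathbb V=R^1q_*\Q$ is a local system on all of $B$, and it is also the first direct image for $J\to B$. By \cite[Section 15]{Zucker}, the Leray filtrations of $H^2(X;\Q)$ and $H^2(J;\Q)$ both have the Hodge structure $H^1(B;\mathbb V)$ as their middle graded piece. The other two pieces for $X$ are of type $(1,1)$. Since polarisable Hodge structures are semisimple and $H^2(Y;\Q)$ injects into $H^2(X;\Q)$, the result follows.
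\end{proof}

The elliptic tails are the only difference between Theorem \ref{thm:surface} and the surface case of the conjecture. They cannot be removed by a further alteration compatible with the map to $B$. Indeed, a curve of positive genus which is dominated by a curve with good reduction itself has good reduction \cite{LL}. A smooth fibration would thus have to come from a different family of curves on $Y$. Our method controls the type of the critical points but gives no way to eliminate them.

\begin{thebibliography}{BLR90}

\bibitem[AP05]{AP} M.~Artebani and G.~P. Pirola, \emph{Algebraic functions with even monodromy}, Proc. Amer. Math. Soc. \textbf{133} (2005), 331--341.

\bibitem[BB17]{BB} F.~Buonerba and F.~Bogomolov, \emph{Dominant classes of projective varieties}, arXiv:1701.08838.

\bibitem[BH00]{BH} F.~Bogomolov and D.~Husem\"oller, \emph{Geometric properties of curves defined over number fields}, preprint, Max-Planck-Institut f\"ur Mathematik, 2000.

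\bibitem[Bir62]{Birch} B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CF08]{CF} C.~Ciliberto and F.~Flamini, \emph{On the branch curve of a general projection of a surface to a plane}, arXiv:0811.0467.

\bibitem[Dim04]{Dimca} A.~Dimca, \emph{Sheaves in topology}, Springer, 2004.

\bibitem[dJ96]{deJong} A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[FL81]{FL} W.~Fulton and R.~Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. \textbf{146} (1981), 271--283.

\bibitem[HM98]{HM} J.~Harris and I.~Morrison, \emph{Moduli of curves}, Springer, 1998.

\bibitem[Lam81]{Lamotke} K.~Lamotke, \emph{The topology of complex projective varieties after S.~Lefschetz}, Topology \textbf{20} (1981), 15--51.

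\bibitem[Lan52]{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952), 373--390.

\bibitem[LL99]{LL} Q.~Liu and D.~Lorenzini, \emph{Models of curves and finite covers}, Compositio Math. \textbf{118} (1999), 61--102.

\bibitem[Mat73]{Mather} J.~N. Mather, \emph{Generic projections}, Ann. of Math. \textbf{98} (1973), 226--245.

\bibitem[Mor65]{Morin} B.~Morin, \emph{Formes canoniques des singularit\'es d'une application diff\'erentiable}, C. R. Acad. Sci. Paris \textbf{260} (1965), 5662--5665 and 6503--6506.

\bibitem[Ser90]{Serre} J.-P. Serre, \emph{Rev\^etements \`a ramification impaire et th\^eta-caract\'eristiques}, C. R. Acad. Sci. Paris S\'er. I \textbf{311} (1990), 547--552.

\bibitem[Whi55]{Whitney} H.~Whitney, \emph{On singularities of mappings of Euclidean spaces. I}, Ann. of Math. \textbf{62} (1955), 374--410.

\bibitem[Zuc79]{Zucker} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979), 415--476.

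\end{thebibliography}

\end{document}
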